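\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\cut}{\operatorname{cut}}
\newcommand{\Mc}{\widetilde M}
\newcommand{\Hs}{\mathsf{H}}
\title{Ground state energy fluctuations in the Edwards-Anderson spin glass:\\ the exact rate of approach to the Gaussian\\ in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent Combining gauge symmetry with a decomposition over length scales, we study the
distribution of the ground state energy of the Gaussian Edwards-Anderson model with $N$ spins.
In two dimensions we prove that its distance from the normal law, in total variation and in
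the Kolmogorov metric, is of exact order $N^{-1/2}$, and that its skewness is negative and of
the same order. In dimension $d\ge3$ we obtain the upper bound $N^{-3/(2d+2)}$. The same
estimates hold for the free energy at every temperature.
\end{abstract}

\section{Introduction}
The minimum of a large family of random variables has a well understood distribution when the
variables are independent. Much less is known when they are strongly correlated, as are the
energies of the configurations of a spin glass. For a short range model one expects the minimum
to behave like a sum of local contributions. However, a change of one coupling may rearrange the
ground state far away, and the decay of correlations on which the usual limit theorems rest is
not available.

Let $H_N(J,S)$ be the energy of a configuration $S$ of $N$ spins with random couplings $J$, and
let $e_N=\frac1N\min_S H_N(J,S)$. We write $\epsilon_N$ and $\sigma_N$ for the mean and the
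standard deviation of $e_N$. Our subject is the law of
\[
x_N=\frac{e_N-\epsilon_N}{\sigma_N},
\]
and in particular the speed at which its density $p_N$ approaches the standard normal density
$\varphi$.

This law has been examined numerically by Bouchaud, Krzakala and Martin \cite{BKM} and by Giberti
and Vernia \cite{GV}. For the two-dimensional Edwards-Anderson model (EA), with linear sizes up
to $11$, the data of \cite{GV} drift from a generalized Gumbel shape towards a Gaussian, with a
skewness compatible with the power $N^{-1/2}$. Here we prove that this power is exact, and that
it governs the whole distribution: for $d=2$, with free or periodic boundary conditions,
\begin{equation}\label{e:main}
\frac{c}{\sqrt N}\le\int|p_N-\varphi|\,dx\le\frac{C}{\sqrt N},
\qquad
-\frac{C}{\sqrt N}\le\E x_N^3\le-\frac{c}{\sqrt N}.
\end{equation}
Thus the rate is that of the Berry-Esseen theorem for independent summands, with no logarithmic
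loss, and it cannot be improved. For $d\ge3$ we prove the upper bound $CN^{-3/(2d+2)}$, which is
$CN^{-3/8}$ on the cubic lattice, and we show that the skewness is still at most $-cN^{-1/2}$.
These two exponents do not match, and the exact rate for $d\ge3$ is left open. No assumption is
made on the number of ground states or on their sensitivity to boundary conditions.

The paper has three further sections. Section 2 defines the model and recalls earlier results.
Section 3 constructs the decomposition over length scales and establishes its properties.
Section 4 contains the main theorem and its proof.

\section{The model}
Let $d\ge2$, $L\ge3$, $\Lambda=\{1,\dots,L\}^d$ and $N=L^d$. Let $E$ be the set of nearest
neighbor bonds of $\Lambda$, with free or periodic boundary conditions, so that $N\le|E|\le dN$.
The EA Hamiltonian \cite{EA} is
\[
H_N(J,S)=-\sum_{b\in E}J_bS_b,\qquad S_b=S_iS_k\quad\hbox{for } b=\{i,k\},
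\]
where $S_i=\pm1$ and the $J_b$ are independent standard Gaussian variables. It is convenient to
work with
\[
M(J)=\max_S\sum_bJ_bS_b=-Ne_N,\qquad \Mc=M-\E M,\qquad v=\Var M,
\]
so that $x_N=-\Mc/\sqrt v$. The function $M$ is convex and Lipschitz. It has a density, because
each of the finitely many sums $\sum_bJ_bS_b$ has one. For almost every $J$ the ground state is
unique up to a global flip. We denote its bond variables by $\tau_b(J)$; then
$\partial_bM=\tau_b$. For $\eta\in\{\pm1\}^\Lambda$, the gauge transformation
$(\eta J)_b=\eta_bJ_b$, with $\eta_b=\eta_i\eta_k$, preserves both the law of $J$ and the
function $M$.

Throughout, $c$ and $C$ are positive constants depending only on $d$, $\|\cdot\|_p$ is the $L^p$
norm over the disorder, $\sd$ is the standard deviation, and $Z$ is a standard normal variable
independent of everything else.

Wehr and Aizenman \cite{WA} proved that $v$ is of order $N$. A Gaussian limit for $x_N$ is
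predicted by the replica computation of \cite{AM}. Chatterjee \cite{C19} proved a central limit
theorem for the random field Ising model by using monotonicity in the boundary condition, and
pointed out that the decay of correlations needed to treat spin glasses in that way was known
only at high temperature. We know of no rate of convergence for the EA ground state energy in the
literature. The mean field model, which is also simulated in \cite{GV}, behaves differently. Its
ground state variance lies between the orders $N^{4/15}$ and $N^{7/15}$ \cite{AL}, and at fixed
low temperature the variance of its free energy is of order $N^{1/3}$ \cite{OA}. We do not
address these exponents, nor the finite size correction to $\epsilon_N$.

One idea from the recent mean field literature is essential for us. Conditionally on a spin
configuration sampled from the Gibbs measure, the Gaussian disorder is log-concave, and gauge
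symmetry allows one to remove the conditioning afterwards. This is used by Aronow and Lopatto
\cite{AL}, and by Marinari, Mourrat and Parisi \cite{MMP} for EA in large dimension; see
\cite{MMP} for further references. It gives access to the inequalities of Brascamp and Lieb
\cite[Theorems 4.1 and 5.1]{BL}, which we need in the following form. Let $X$ have the standard
Gaussian density on $\R^m$ multiplied by a log-concave function, for example a multiple of the
indicator of a convex set. Then, for every polynomial $f$ and every $a\in\R^m$,
\begin{equation}\label{e:BL}
\Var f(X)\le\E|\nabla f(X)|^2,\qquad \|a\cdot(X-\E X)\|_4\le3^{1/4}|a| .
\end{equation}

\section{The method}
We expand $\Mc$ in Hermite polynomials and remove the terms progressively, according to their
spatial extent. At each scale, the part being removed is compared with an independent Gaussian.
The comparison uses Gaussian integration by parts, as in \cite{C09,NP}. For normal approximation
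of sums with several scales of dependence in another setting, see \cite{F}.

For a multi-index $\alpha=(\alpha_b)_{b\in E}$ of nonnegative integers, let $h_\alpha(J)$ be the
orthonormal Hermite polynomial of degree $\alpha_b$ in $J_b$, and let
$|\alpha|=\sum_b\alpha_b$. Write
\[
\Mc=\sum_{\alpha\ne0}m_\alpha h_\alpha .
\]
Given a partition $\pi$ of $\Lambda$ into blocks $B$, let $E_B$ be the set of bonds with both
ends in $B$, and let $\cut(\pi)$ be the set of the remaining bonds. For a centered function $F$
define
\[
\Pi_\pi F=\sum_{B\in\pi}\E[F\mid J_b,\ b\in E_B].
\]
This is the orthogonal projection which keeps the $h_\alpha$ whose support lies in a single
$E_B$. The first lemma bounds what the projection discards.

\begin{lemma}\label{l:cut}
For every partition $\pi$, we have $\|\Mc-\Pi_\pi\Mc\|_4\le C|\cut(\pi)|^{1/2}$.
\end{lemma}

\begin{proof}
Put $A=\cut(\pi)$. Let $J^a$ be obtained from $J$ by multiplying the couplings in $A$ by
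$a\in[0,1]$. Then
\[
\Delta:=M(J)-M(J^0)=\int_0^1Y_a\,da,\qquad Y_a=\sum_{b\in A}J_b\,\tau_b(J^a).
\]
Fix $a>0$. The set $\mathcal C_S$ of those $J$ for which $S$ is a ground state of $J^a$ is a
convex cone. Up to null sets and the identification of $S$ with $-S$, these cones partition
$\R^E$. The gauge transformation $\eta=S$ maps $\mathcal C_S$ onto the cone $\mathcal C_+$ of the
constant configuration, and turns $Y_a$ into $\sum_{b\in A}J_b$. Hence $Y_a$ is distributed as
$\sum_{b\in A}J_b$ conditioned on $J\in\mathcal C_+$. By (\ref{e:BL}) and Minkowski's inequality,
\[
\|\Delta-\E\Delta\|_4\le3^{1/4}|A|^{1/2}.
\]
Now $M(J^0)$ is a sum of functions of the separate blocks, so after centering it is fixed by
$\Pi_\pi$. Therefore $(1-\Pi_\pi)\Mc=(1-\Pi_\pi)(\Delta-\E\Delta)$.

It remains to bound $\Pi_\pi$ on $L^4$. Number the blocks, and write $\Pi_\pi F=\sum_jF_j$ with
independent centered terms. Let $d_j$ be the martingale differences of $F$ obtained by revealing
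the couplings of the blocks in order. Then $F_j$ is the conditional expectation of $d_j$ given the
$j$-th block. Thus
\[
\E(\Pi_\pi F)^4\le3\Big(\sum_j\E F_j^2\Big)^2+\sum_j\E F_j^4
\le3\|F\|_2^4+\E\Big(\sum_jd_j^2\Big)^2\le C\|F\|_4^4,
\]
where the last step is Burkholder's square function inequality \cite{Bu}.
\end{proof}

Taking all blocks to be single sites gives $\|\Mc\|_4\le C\sqrt N$, and in particular $v\le CN$.

We next introduce the length scales. Regard $\Lambda$ as a subset of $\R^d$, also in the periodic
case. A \emph{wall} is one of the hyperplanes $\{x_j=k+\frac12\}$, with $1\le j\le d$ and
$1\le k<L$. Let $|b|$ be the number of walls separating the ends of $b$. It equals $1$, except
for the bonds which close the torus, for which it equals $L-1$. Hence $\sum_b|b|\le2dN$.

For $\alpha\ne0$, consider the ends of all the bonds with $\alpha_b>0$. The \emph{range}
$r=r(\alpha)\ge1$ is the number of walls which have such ends on both sides. For $s>0$ set
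\begin{equation}\label{e:flow}
G_s=\sum_{\alpha\ne0}e^{-sr}m_\alpha h_\alpha,\qquad W_s=\Mc-G_s,\qquad
D_s=\frac{dW_s}{ds}=\sum_{\alpha\ne0}re^{-sr}m_\alpha h_\alpha .
\end{equation}
Roughly, $W_s$ is the part of the energy which lives on scales larger than $1/s$.

There is a second description of $G_s$. Select each wall independently with probability
$1-e^{-s}$, and let $\pi$ be the partition of $\Lambda$ cut out by the selected walls. The term
$h_\alpha$ survives $\Pi_\pi$ with probability $e^{-sr}$. Denoting the average over the walls by
$\mathbf E_s$, we get
\begin{equation}\label{e:avg}
G_s=\mathbf E_s\,\Pi_\pi\Mc .
\end{equation}
In particular, all the functions in (\ref{e:flow}) belong to the finite dimensional space
$\mathcal V$ spanned by the $\Pi_\pi\Mc$. The elements of $\mathcal V$ are centered, Lipschitz and
gauge invariant.

\begin{lemma}\label{l:range}
We have
\begin{equation}\label{e:range}
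\sum_{\alpha\ne0} r(\alpha)m_\alpha^2\le CN,\qquad
\int_0^\infty\frac{\|W_s\|_2^2}{s^2}\,ds\le CN,\qquad \|W_s\|_4^2\le CNs .
\end{equation}
\end{lemma}

\begin{proof}
Apply Lemma \ref{l:cut} to the partition defined by a single wall. The sum of $m_\alpha^2$ over
the $\alpha$ which straddle that wall is then at most $C$ times the number of bonds that it
separates. Summing over the walls gives the first bound. The second follows from the first, since
\[
\int_0^\infty\frac{(1-e^{-sr})^2}{s^2}\,ds=r\int_0^\infty\frac{(1-e^{-x})^2}{x^2}\,dx .
\]
Finally, $\mathbf E_s|\cut(\pi)|\le s\sum_b|b|$. By (\ref{e:avg}) and Lemma \ref{l:cut},
$\|W_s\|_4\le C\,\mathbf E_s|\cut(\pi)|^{1/2}\le C\sqrt{Ns}$.
\end{proof}

The first bound in (\ref{e:range}) controls the sum over all scales at once. This is what will
prevent the loss of a logarithm in two dimensions. We also need to know that the shortest scale
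carries a fixed fraction of the variance.

\begin{lemma}\label{l:lower}
We have $\E[J\cdot\nabla M]\ge cN$ and $v\ge\Var G_1\ge cN$.
\end{lemma}

\begin{proof}
Fix a bond $b$, one of its ends $i$, and all the couplings except $J_b$. Then
$M=\max(A_++J_b,A_--J_b)$, where $A_\pm$ is the maximum of the other terms under the constraint
$S_b=\pm1$. Thus $\tau_b$ is the sign of $J_b-t$, with $t=(A_--A_+)/2$. Flipping the spin at $i$
shows that
\[
|t|\le\sum_{b'\ni i,\ b'\ne b}|J_{b'}| .
\]
Consequently $\E[J_b\partial_bM]=2\E\varphi(t)\ge c$, which gives the first claim. The Hermite
coefficient of $M$ along $(J_b^2-1)/\sqrt2$ is $\E[J_b\partial_bM]/\sqrt2$. There are at least $N$
bonds with $|b|=1$, and for these the corresponding term has range $1$. This gives the second
claim.
\end{proof}

For a centered function $F=\sum f_\alpha h_\alpha$ in $L^2$ and for $W\in\mathcal V$, define
\[
u_F=\sum_{\alpha\ne0}\frac{f_\alpha}{|\alpha|}h_\alpha,\qquad
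\Gamma(F,W)=\nabla u_F\cdot\nabla W .
\]
Gaussian integration by parts gives $\E[F\psi]=\E[\nabla u_F\cdot\nabla\psi]$ whenever $\psi$ and
its gradient are square integrable. In particular $\E\Gamma(F,W)=\Cov(F,W)$. The error in a normal
approximation is measured by the fluctuations of $\Gamma$. The Gaussian Poincar\'e inequality
would bound these through the second derivatives of both $u_F$ and $W$, and those of $W$ are
singular. The next lemma shows that only $u_F$ matters. Put
\[
K(F)^2=\E\sum_{b}\Big(\sum_{b'}|\partial_b\partial_{b'}u_F|\Big)^2 .
\]

\begin{lemma}\label{l:gamma}
If $F$ is centered and gauge invariant, then $\sd\Gamma(F,\Pi_\pi\Mc)\le K(F)$ for every partition
$\pi$. In particular,
\begin{equation}\label{e:gamma}
\sd\Gamma(F,\Mc)\le K(F),\qquad\sd\Gamma(F,G_s)\le K(F).
\end{equation}
\end{lemma}

\begin{proof}
Truncating the Hermite expansion by degree preserves gauge invariance, and both sides are
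continuous in $F\in L^2$. We may therefore assume that $u=u_F$ is a polynomial.

For each block $B$, let $J^B$ be a vector of couplings on the whole of $E$ which agrees with $J$
on $E_B$ and consists of new independent standard Gaussians elsewhere. Let $X$ be the Gaussian
vector formed by $J$ and all the new variables. Define
\[
\Phi=\sum_{B\in\pi}\sum_{b\in E_B}\tau_b(J^B)\,\partial_bu(J).
\]
For $b\in E_B$ we have $\E[\tau_b(J^B)\mid J]=\partial_b\Pi_\pi\Mc$, and this derivative vanishes
for $b\in\cut(\pi)$. Hence $\Gamma(F,\Pi_\pi\Mc)=\E[\Phi\mid J]$, and it suffices to bound
$\Var\Phi$.

Given a family $(S^B)_{B\in\pi}$ of configurations on $\Lambda$, the event that $S^B$ is a ground
state of $J^B$ for every $B$ is a convex cone in $X$. Up to null sets and global flips of the
$S^B$, these cones partition the space. Define $\eta$ by $\eta_i=S^B_i$ for $i\in B$. Apply the
gauge transformation $\eta$ to $J$ and, for each $B$, the gauge transformation $S^B$ to the new
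variables of $J^B$. Since $\eta$ and $S^B$ agree on $B$, this sends every $J^B$ to $S^BJ^B$. It
preserves the law of $X$, and it maps the given cone onto the cone $\mathcal C_+$ for which all
the configurations are constant. Moreover $(\partial_bu)(\eta J)=\eta_b\,\partial_bu(J)$, so it
turns $\Phi$ into
\[
\Phi_+=\sum_{b\notin\cut(\pi)}\partial_bu(J).
\]
Thus $\Phi$ is distributed as $\Phi_+$ conditioned on $\mathcal C_+$. By (\ref{e:BL}),
\[
\Var\Phi\le\E\Big[\sum_b\Big(\sum_{b'}|\partial_b\partial_{b'}u(J)|\Big)^2\ \Big|\ \mathcal C_+\Big].
\]
The integrand is gauge invariant. Its conditional mean is therefore the same on every cone, and
equals $K(F)^2$. The bounds (\ref{e:gamma}) follow from the choice $\pi=\{\Lambda\}$ and from
(\ref{e:avg}).
\end{proof}

It remains to estimate $K$. This is the only step in which the dimension affects an exponent.

\begin{lemma}\label{l:K}
We have $K(G_1)^2\le CN$ and $\displaystyle\int_0^1s^dK(D_s)^2\,ds\le CN$.
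\end{lemma}

\begin{proof}
Choose one end of each bond, and let $\ell(b,b')$ be the $\ell^1$ distance in $\R^d$ between the
chosen ends of $b$ and $b'$. For $0<s\le1$ we have
$\sum_{b'}(1+s\ell(b,b'))^{-d-1}\le Cs^{-d}$. By the Cauchy-Schwarz inequality,
\[
K(F)^2\le Cs^{-d}\sum_{b,b'}(1+s\ell(b,b'))^{d+1}\,\E(\partial_b\partial_{b'}u_F)^2 .
\]
Orthogonality of the Hermite polynomials gives
\[
\E(\partial_b\partial_{b'}u_F)^2
=\sum_{\alpha\ne0}\frac{\alpha_b(\alpha_{b'}-\delta_{bb'})}{|\alpha|^2}f_\alpha^2 .
\]
A term is nonzero only if both bonds lie in the support of $\alpha$, and then
$\ell(b,b')\le r(\alpha)$. Also
$\sum_{b,b'}\alpha_b(\alpha_{b'}-\delta_{bb'})\le|\alpha|^2$. Therefore
\[
K(F)^2\le Cs^{-d}\sum_{\alpha\ne0}(1+sr)^{d+1}f_\alpha^2 .
\]
For $F=G_1$ and $s=1$ the right side is at most $Cv$. For $F=D_s$ we obtain
\[
s^dK(D_s)^2\le C\sum_{\alpha\ne0} r^2e^{-sr}m_\alpha^2 .
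\]
Integrate in $s$ and use the first bound in (\ref{e:range}).
\end{proof}

\section{Results}
Set
\[
\delta_N=N^{-3/(2d+2)} .
\]
Thus $\delta_N\ge N^{-1/2}$, with equality when $d=2$.

\begin{theorem}\label{t:main}
For every $d\ge2$ and $L\ge3$, with free or periodic boundary conditions,
\begin{gather}
\int|p_N-\varphi|\,dx\le C\delta_N,\label{e:TV}\\
-C\delta_N\le\E x_N^3\le-cN^{-1/2},\qquad|\E x_N^4-3|\le C\delta_N.\label{e:mom}
\end{gather}
For $d=2$ we also have
\begin{equation}\label{e:Kol}
\sup_{x\in\R}\,|\mathbb P(x_N\le x)-\mathbb P(Z\le x)|\ge cN^{-1/2}.
\end{equation}
\end{theorem}

The left side of (\ref{e:Kol}) is at most half the left side of (\ref{e:TV}), so the theorem
contains (\ref{e:main}). We first prove the upper bounds for smooth test functions, then pass to
total variation, and finally turn to the lower bounds.

We begin by separating a short range part of $\Mc$ which is uncorrelated with the rest. Let
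\[
a_1=\frac{\Cov(\Mc,G_1)}{\Var G_1},\qquad P=a_1G_1,\qquad U=\Mc-P .
\]
Since $e^{-r}\ge e^{-2r}$, we have $a_1\ge1$. The Cauchy-Schwarz inequality and Lemma
\ref{l:lower} give $a_1\le C$. By construction $\Cov(P,U)=0$, and $\Var P=v-\Var U\ge cN$.

For a test function $f$ and $w\in[0,1]$, let $f_w(x)=\E f(x+\sqrt{1-w}\,Z)$. For $W\in\mathcal V$
with $\Var W\le v$, define
\[
I_f(W)=\E f_w(W/\sqrt v),\qquad w=\Var W/v .
\]
In words, the variance missing from $W$ is supplied by an independent Gaussian.

\begin{proposition}\label{p:smooth}
Let $f$ be smooth, with derivatives of polynomial growth.
\begin{itemize}
\item[(i)] If $|f'''(x)|\le1+|x|$ for all $x$, then $|\E f(x_N)-\E f(Z)|\le C\delta_N$.
\item[(ii)] If $|f|\le1$, then $|I_f(U)-\E f(Z)|\le C\delta_N$.
\end{itemize}
\end{proposition}

\begin{proof}
In case (i) the hypothesis is invariant under $x\mapsto-x$, so it suffices to estimate
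$I_f(\Mc)=\E f(-x_N)$. Put $s_0=N^{-1/(d+1)}$, so that
\begin{equation}\label{e:s0}
s_0^{3/2}=N^{-1/2}s_0^{1-d/2}=\delta_N .
\end{equation}
We follow a path in $\mathcal V$ made of two pieces. The first is $W_s$, with $s$ going from $s_0$
to $1$. The second is $\Mc-aG_1$, with $a$ going from $1$ to $0$ in case (i), and from $1$ to
$a_1$ in case (ii). The path ends at $\Mc$ or at $U$, respectively. Along it,
\begin{align*}
v-\Var W_s&=\sum_{\alpha\ne0}(2e^{-sr}-e^{-2sr})m_\alpha^2\ge\Var G_1,\\
v-\Var(\Mc-aG_1)&=a(2a_1-a)\Var G_1 .
\end{align*}
Hence $w\le1$ in case (i), and $w\le1-c$ in case (ii) by Lemma \ref{l:lower}. In case (ii) the
three derivatives can thus be placed on the Gaussian kernel. In both cases, along the whole path,
\begin{equation}\label{e:f3}
|f_w'''(x)|\le C(1+|x|).
\end{equation}

At the initial point, let $w=\Var W_{s_0}/v$ and note that $\E f(Z)=\E f_w(\sqrt w\,Z)$. The
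variables $W_{s_0}/\sqrt v$ and $\sqrt w\,Z$ have the same first two moments. By (\ref{e:range}),
both have $L^4$ norm at most $C\sqrt{s_0}$. Taylor's formula and (\ref{e:f3}) give
\[
|I_f(W_{s_0})-\E f(Z)|\le C(s_0^{3/2}+s_0^2)\le C\delta_N .
\]

Now let $W$ move along the path with velocity $F$. We have $\partial_wf_w=-\frac12f_w''$, and the
derivative of $w$ is $2\Cov(F,W)/v$. After an integration by parts, the derivative of $I_f(W)$ is
\begin{align*}
\dot I_f&=\frac1{\sqrt v}\,\E\big[Ff_w'(W/\sqrt v)\big]-\frac{\Cov(F,W)}{v}\,\E f_w''(W/\sqrt v)\\
&=\frac1v\Cov\big(\Gamma(F,W),\,f_w''(W/\sqrt v)\big).
\end{align*}
We may subtract the constant $f_w''(0)$ inside the covariance. By (\ref{e:f3}) and
(\ref{e:gamma}),
\begin{equation}\label{e:speed}
|\dot I_f|\le CK(F)\left(\frac{\|W\|_2}{N^{3/2}}+\frac{\|W\|_4^2}{N^2}\right).
\end{equation}

On the second piece, $F=\pm G_1$ and $\|W\|_4\le C\sqrt N$. By Lemma \ref{l:K}, this piece
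contributes at most $CN^{-1/2}$. On the first piece, $F=D_s$ and $s^{1-d/2}\le s_0^{1-d/2}$. The
Cauchy-Schwarz inequality and Lemmas \ref{l:range} and \ref{l:K} give
\begin{align*}
\int_{s_0}^1\|W_s\|_2K(D_s)\,ds
&\le s_0^{1-d/2}\int_0^1\frac{\|W_s\|_2}{s}\,s^{d/2}K(D_s)\,ds\le CNs_0^{1-d/2},\\
\int_{s_0}^1\|W_s\|_4^2K(D_s)\,ds
&\le CNs_0^{1-d/2}\int_0^1s^{d/2}K(D_s)\,ds\le CN^{3/2}s_0^{1-d/2}.
\end{align*}
By (\ref{e:speed}) and (\ref{e:s0}), the first piece contributes at most $C\delta_N$.
\end{proof}

Part (i), applied to multiples of $x^3$ and $x^4$, gives $|\E x_N^3|\le C\delta_N$ and the
kurtosis bound in (\ref{e:mom}).

To reach total variation we must put back $P$, for a test function which is merely bounded.
Continuing along the path would cost a logarithm. Instead we use Stein's equation in one variable,
with the other variable as a parameter. This device comes from Pimentel \cite{Pi} and Tudor
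\cite{Tu}. We recall the standard estimate \cite[Lemma 2.4]{CGS}: if $k$ is bounded and
continuous and $\E k(Z)=0$, then the unique bounded solution of $g'-xg=k$ satisfies
\begin{equation}\label{e:stein}
\|g\|_\infty\le\sqrt{\pi/2}\,\|k\|_\infty,\qquad\|g'\|_\infty\le2\|k\|_\infty .
\end{equation}

\begin{proof}[Proof of (\ref{e:TV})]
Let $f$ be smooth and compactly supported, with $|f|\le1$. Put $\rho=\sd P$ and
$h(z)=f(\rho z/\sqrt v)$. For each $y$, let $g(\cdot,y)$ be the bounded solution of
\[
\partial_xg-xg=h(x+y)-\E h(Z+y).
\]
By (\ref{e:stein}), $|g|\le\sqrt{2\pi}$ and $|\partial_xg|\le4$.

We claim that $\partial_yg$ is also bounded by a numerical constant. It is the bounded solution of
the same equation with $h'$ in place of $h$. Differentiating the equation in $x$, we see that the
bounded function $\psi=\partial_yg-\partial_xg$ satisfies
\[
\partial_x\psi-x\psi=-g(x,y)-\E h'(Z+y).
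\]
The left side has zero Gaussian mean in $x$, so the right side equals $\E g(Z,y)-g(x,y)$. A second
use of (\ref{e:stein}) gives $|\psi|\le2\pi$, which proves the claim.

Evaluate $g$ and its derivatives at $(P/\rho,U/\rho)$. Since $\rho^2=v-\Var U$, integration by
parts yields
\begin{align*}
\E f(\Mc/\sqrt v)-I_f(U)&=\E\big[\partial_xg-(P/\rho)\,g\big]\\
&=\rho^{-2}\,\E\big[(\rho^2-\Gamma(P,P))\,\partial_xg-\Gamma(P,U)\,\partial_yg\big].
\end{align*}
Here $\Gamma(P,P)$ has mean $\rho^2$ and $\Gamma(P,U)$ has mean zero. By (\ref{e:gamma}) and Lemma
\ref{l:K}, both have standard deviation at most $C\sqrt N$. As $\rho^2\ge cN$, the difference is
at most $CN^{-1/2}$ in absolute value. Add Proposition \ref{p:smooth}(ii) and take the supremum
over $f$.
\end{proof}

We now move to the lower bounds. The third cumulant of a convex function of Gaussian variables is
known to be nonnegative. This follows from a convexity theorem of Chen \cite{Ch}, and was noted
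earlier in special cases by Panchenko \cite{Pa}. We need a quantitative version, which we derive
from the variational inequality of Bou\'e and Dupuis \cite{BD}. If $X_t$ is a Brownian motion in
$\R^n$, $\psi$ is Lipschitz and $a_t$ is bounded and progressively measurable, that inequality
reads
\begin{equation}\label{e:BD}
\log\E e^{\psi(X_1)}\ge\E\Big[\psi\Big(X_1+\int_0^1a_t\,dt\Big)-\frac12\int_0^1|a_t|^2dt\Big].
\end{equation}
(The Lipschitz case follows from the bounded case by truncation.)

\begin{proposition}\label{p:third}
Let $F$ be convex and Lipschitz on $\R^n$, let $J$ be a standard Gaussian vector, and let
$T=\E[J\cdot\nabla F(J)]$. Then
\[
\E\big(F(J)-\E F(J)\big)^3\ge\frac{T^3}{4n^2}.
\]
\end{proposition}

\begin{proof}
By convolution with a narrow Gaussian and dominated convergence, we may assume that $F$ is smooth,
with bounded derivatives of all positive orders. Take $J=X_1$, and let $\mathcal F_t$ be the
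Brownian filtration. Set
\[
\Hs=\nabla^2F(X_1),\qquad\Hs_t=\E[\Hs\mid\mathcal F_t],\qquad
\mu_t=\E[\nabla F(X_1)\mid\mathcal F_t],\qquad V=\int_0^1\mu_t\,dt .
\]
The vector $\mu_t$ is a function of $X_t$, with Jacobian $\Hs_t$. Also $T=\E\Tr\Hs\ge0$. The
martingale representation of $F(X_1)$ gives
\[
\Var F=\int_0^1\E|\mu_t|^2dt=\E[\nabla F(X_1)\cdot V].
\]
Apply (\ref{e:BD}) with $\psi=\lambda F$ and $a_t=\lambda\mu_t$, and expand as
$\lambda\downarrow0$:
\[
\log\E e^{\lambda F}\ge\lambda\E F+\frac{\lambda^2}2\Var F
+\frac{\lambda^3}2\E[V\cdot\Hs V]+O(\lambda^4).
\]
Comparison with the cumulant expansion of the left side shows that
\begin{equation}\label{e:k3}
\E(F-\E F)^3\ge3\,\E[V\cdot\Hs V].
\end{equation}

To bound the right side from below, we test it against $\zeta=\int_0^1(1-2t)\,dX_t$. This Gaussian
vector is independent of $X_1$. Its covariance matrix is $\frac13$ times the identity, and its
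covariance with $X_t$ is $t(1-t)$ times the identity. Hence $\E[\zeta\cdot\Hs\zeta]=T/3$. Gaussian
integration by parts gives
\[
\E[\zeta\cdot\Hs\mu_t]=t(1-t)\,\E\Tr(\Hs\Hs_t)=t(1-t)\,\E\Tr\Hs_t^2\ge t(1-t)\frac{T^2}{n},
\]
and so $\E[\zeta\cdot\Hs V]\ge T^2/(6n)$. Since $\Hs$ is positive semidefinite, the Cauchy-Schwarz
inequality yields
\[
\frac{T^4}{36n^2}\le\frac T3\,\E[V\cdot\Hs V].
\]
Together with (\ref{e:k3}), this proves the proposition.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{t:main}]
Apply Proposition \ref{p:third} to $M$, with $n=|E|\le dN$. Lemma \ref{l:lower} gives $T\ge cN$,
so $\E\Mc^3\ge cN$. Since $v\le CN$, we get $\E x_N^3\le-c_0N^{-1/2}$ for some $c_0=c_0(d)>0$.
This completes (\ref{e:mom}).

Now let $d=2$. We show that this skewness cannot come from the far tails alone. Fix a smooth even
function $\chi$ with compact support, equal to $1$ on $[-1,1]$. For $R\ge1$ put
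\[
f(x)=x^3\chi(x/R),\qquad g(x)=x^3-f(x).
\]
Both functions are odd, so $\E f(Z)=\E g(Z)=0$. The function $g'''$ vanishes on $[-R,R]$ and is
bounded uniformly in $R$, so $|g'''(x)|\le C|x|/R$. Proposition \ref{p:smooth}(i) then gives
$|\E g(x_N)|\le CR^{-1}N^{-1/2}$. Choosing $R$ large, independently of $N$, we obtain
\[
\frac{c_0}{2\sqrt N}\le|\E f(x_N)-\E f(Z)|
\le\sup_x|\mathbb P(x_N\le x)-\mathbb P(Z\le x)|\int|f'|\,dx,
\]
which is (\ref{e:Kol}).
\end{proof}

The argument is not restricted to zero temperature. For $0<\beta<\infty$, replace $M$ by
\[
M_\beta=\beta^{-1}\log\sum_S\exp\Big(\beta\sum_bJ_bS_b\Big).
\]
Then Theorem \ref{t:main} holds for the standardized free energy, with constants depending on $d$
and $\beta$, and with (\ref{e:TV}) read as a bound on the total variation distance. Indeed,
$M_\beta$ is convex, Lipschitz and gauge invariant, and it is additive over disconnected blocks.
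Only three lemmas need a change.

In Lemmas \ref{l:cut} and \ref{l:gamma}, let $\tau$ be the bond variables of a configuration
sampled from the Gibbs measure, independently for the different $J^B$ given the couplings. Then
$\nabla M_\beta=\E[\tau\mid J]$. Conditioning on the sampled configurations multiplies the Gaussian
density by Gibbs weights of the form $\exp\beta(\sum_bJ_bS_b-M_\beta(J))$. These are log-concave
in the couplings, and they replace the indicators of the cones. In Lemma \ref{l:cut} the integrand
becomes $\E[Y_a\mid J]$, whose centered $L^4$ norm is at most that of $Y_a$. In Lemma
\ref{l:lower} one has $\partial_bM_\beta=\tanh\beta(J_b-t)$, where $t$ does not depend on $J_b$
and obeys the same bound as before. Hence
\[
\E[J_b\partial_bM_\beta]=\beta\,\E\cosh^{-2}\beta(J_b-t)\ge c(d,\beta)>0 .
\]

In conclusion, the ground state energy of the two-dimensional EA model approaches the Gaussian at
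exactly the rate $N^{-1/2}$ suggested by the skewness data of \cite{GV}. The Gumbel-like shape seen
there at small sizes is a finite size effect, although its skewness has the correct sign for every
$L\ge3$. Planarity plays no role in the proof. What singles out $d=2$ is that the factor
$s^{1-d/2}$ in the proof of Proposition \ref{p:smooth} is then equal to one. To reach the rate
$N^{-1/2}$ in three dimensions, a better control of the intermediate scales is needed.

\end{document}
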